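\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Sound at arbitrarily long wavelengths\\ in a regularized dilute Bose gas}
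\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a dilute, weakly coupled Bose gas in the continuum whose Hamiltonian contains two
cutoffs that do not depend on the volume. In the thermodynamic limit we bound the static density
response at all wavelengths, and we show that the structure factor equals
$|k|/\sqrt{16\pi\rho\fa}$ up to a small relative error, uniformly as $k\to0$. It follows that the
density is a Lipschitz function of the chemical potential, and that the ground state defines a
unique point process, which is hyperuniform.
\end{abstract}

\tableofcontents

\section{Introduction}

The bosons in this paper live on the torus $\Lambda=(\R/L\Z)^3$, where $L$ is a large integer.
Functions on $\R^3$ are transferred to $\Lambda$ by summing over periods. A configuration $X$ is a
finite sum of unit point masses. We write $X(h)=\sum_{z\in X}h(z)$ and $N=X(1)$, and $X\pm x$ is
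$X$ with a particle added or removed at $x$. The bosonic Fock space is $L^2(dX)$, where
$dX=\frac1{N!}dx_1\cdots dx_N$ on the $N$-particle sector, and $(a_x\Psi)(X)=\Psi(X+x)$.

The pair potential $v$ depends on a small number $\eps$ and a large number $n$:
\begin{equation}
 w(x)=\frac{e^{-|x|}}{8\pi},\qquad v=g\,w*w,\qquad \widehat v(k)=\frac{g}{(1+k^2)^{4}},\qquad
 g=\frac{\eps}{n}.
\end{equation}
It is positive and radial, its range is of order one, and its scattering length $\fa$ satisfies
$8\pi\fa=g+O(g^2)$. The first cutoff weakens the interaction where the local density
$\nu=w*X$ is very large.

\begin{assumption}\label{ass:F}
The function $F$ is smooth on $[0,\infty)$, and $F(t)=t^2/2$ for $t\le t_*$, where $t_*\ge6$ is
arbitrary. Moreover $0<F''\le1$ and $t|F'''(t)|\le\frac32F''(t)$, and $F''(t)$ is a multiple of
$t^{-3/2}$ for large $t$.
\end{assumption}

The potential energy is
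\begin{equation}\label{eq:U}
 U(X)=\eps n\int_\Lambda F\big(\nu(x)/n\big)\,dx-\tfrac12v(0)N .
\end{equation}
It is exactly $\sum_{i<j}v(x_i-x_j)$ whenever $\nu\le t_*n$. The density of the gas will be between
about $n/2$ and $2n$. The second cutoff adds rare long jumps to the kinetic energy:
\begin{equation}\label{eq:T}
 Th=-\Delta h+\beta(h-J*h),\qquad J(x)\propto e^{-\sqrt{1+|x|^2/\ell^2}},\qquad \int J=1,\qquad
 0<\beta\le\ell^{-3}.
\end{equation}
Its symbol satisfies $p^2\le T(p)\le(1+C\beta\ell^2)p^2$, and $\beta$ may be as small as we like.
The Hamiltonian is
\begin{equation}\label{eq:H}
 H=\sum_{z\in X}T_z+U(X)-\mu N-\lambda\int_\Lambda(a_x+a_x^*)\,dx,\qquad
 \mu\in[\eps/2,2\eps],\quad\lambda\in[0,1].
\end{equation}
The last term is the usual symmetry breaking field, and it is removed after the limit $L\to\infty$.
Since $F(t)\ge6t-18$, we have $U-\mu N\ge\eps N-18\eps nL^3$, so $H$ has compact resolvent. For
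$\lambda>0$ its lowest eigenvalue $E$ is simple, and the normalized ground state $\Psi$ is positive
and translation invariant. We write $\av{\,\cdot\,}$ for expectations in $\Psi$, and set
\begin{equation}
 \rho=\av N/L^3,\qquad \rho_\mu=\mu/g,\qquad c_s=\sqrt{2\mu}\approx\sqrt{16\pi\rho_\mu\fa}.
\end{equation}
Thus $c_s$ is Bogoliubov's speed of sound.

The \emph{static response} of a real function $f(X)$ is
\begin{equation}
 \chi(f)=-\frac{d^2}{d\theta^2}\Big|_{\theta=0}\inf\Spec(H+\theta f)
 =2\big\langle(f-\av f)\Psi,(H-E)^{-1}(f-\av f)\Psi\big\rangle .
\end{equation}
For $0\ne k\in\frac{2\pi}L\Z^3$, the \emph{dynamic structure factor} $S(k,d\omega)$ is the spectral
measure of $H-E$ in the vector $\sqrt{2/\av N}\sum_{z\in X}\cos(k\cdot z)\Psi$. Its total mass
$S(k)$ is the \emph{static structure factor}.

\begin{theorem}[Sound]\label{thm:main}
Fix $F$ and $\eta\in(0,1)$. Take $\ell$ sufficiently large, then any $\beta\in(0,\ell^{-3}]$, then
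$\eps$ sufficiently small, and then $n$ sufficiently large. For each $\lambda\in(0,1]$ there is an
$L_0$ such that, for $L\ge L_0$ and $\mu\in[\eps/2,2\eps]$, we have $|\rho/\rho_\mu-1|\le\eta$ and
the following.

\emph{(i)} Every real $h\in H^4(\Lambda)$ satisfies
\begin{equation}\label{eq:GD}
 \chi\big(X(h)\big)\le\frac{1+\eta}{L^3}\sum_k\frac{|\widehat h(k)|^2}{\widehat v(k)} .
\end{equation}

\emph{(ii)} If $\lambda\le k^2\le\mu/\ell$, then
\begin{equation}\label{eq:S}
 \Big|\frac{c_sS(k)}{|k|}-1\Big|\le\eta,\qquad
 \int\Big(\frac{\omega}{c_s|k|}+\frac{c_s|k|}{\omega}-2\Big)S(k,d\omega)\le\eta\,S(k).
\end{equation}
\end{theorem}

The second inequality in \eqref{eq:S} says that almost all of a density wave oscillates with a
frequency close to $c_s|k|$. The parameters $\ell,\beta,\eps,n$ do not depend on $\lambda$. So if we
let $L\to\infty$ and then $\lambda\to0$, \eqref{eq:S} holds for \emph{every} small $k\neq0$, for one
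fixed Hamiltonian at one fixed density. Our second theorem concerns the gas without the field.

\begin{theorem}[Compressibility, uniqueness and hyperuniformity]\label{thm:zero}
Choose $\ell,\beta,\eps,n$ as in Theorem~\ref{thm:main}, and let $\lambda=0$.

\emph{(i)} Let $p(\mu)$ be any limit point of the pressures $-E/L^3$ as $L\to\infty$. Then $p$ is
continuously differentiable on $(\eps/2,2\eps)$, and
$0\le p'(\mu')-p'(\mu)\le(1+\eta)(\mu'-\mu)/g$ for $\mu<\mu'$.

\emph{(ii)} Fix $\mu$, and call a sequence of translation invariant states minimizing if its energy
is $E+o(L^3)$. Every sequence $L\to\infty$ has a subsequence along which the particle positions, in
all minimizing sequences, converge in law to one and the same point process on $\R^3$. This process
satisfies
\begin{equation}\label{eq:hyper}
 \Var X(h)\le(1+\eta)\frac{\rho_\mu}{c_s}\,\|\nabla h\|_2\,\|(1-\Delta)^2h\|_2,\qquad
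 h\in C_c^\infty(\R^3).
\end{equation}
\end{theorem}

By (i) the compressibility is bounded and there is no first order transition in the density, however
weak. By (ii) the variance of $X(h(\cdot/r))$ is $O(r^2)$ as $r\to\infty$. In the ideal gas it is of
order $r^3$.

\begin{remark}[The regime]
We have $\rho\fa^3\sim\eps^3n^{-2}$, and $\rho\fa$ times the square of the range is of order $\eps$.
These are the two quantities that are small in the lower bound of Brietzke, Fournais and Solovej
\cite{BFS}. The potential is soft, with many particles within its range, as in \cite{GS}.
\end{remark}

\begin{remark}[What is not proved]
Our proof needs both cutoffs. It does not cover the unmodified Hamiltonian
$\sum-\Delta_i+\sum_{i<j}v(x_i-x_j)$, hard spheres, or the limit $\rho\to0$ at fixed $v$. The cutoffs
make the wave function vary slowly at \emph{every} configuration, however unlikely
(Lemma~\ref{lem:harnack}). A bounded potential alone should not be expected to achieve this, see
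\cite{KKS}. Also, \eqref{eq:S} locates the spectral weight of density waves. It is not a lower bound
on the whole excitation spectrum.
\end{remark}

The linear dispersion law goes back to Bogoliubov \cite{Bo}, and its relation to the slope of $S(k)$
to Feynman \cite{Fe}. Cornean, Derezi\'nski and Zi\'n \cite{CDZ} formulated these predictions as
conjectures about the thermodynamic limit.

The ground state energy is by now well understood. The leading term was established in \cite{Dy,LY}.
The paper \cite{BFS} bounded the correction from below by a term of the correct order. The
Lee--Huang--Yang constant was obtained as a lower bound in \cite{FS1,FS2} and as an upper bound in
\cite{YY} and, for hard spheres, in \cite{BBCOS}. An upper bound with the next term is in
\cite{BOSS}. Recent preprints prove condensation in the thermodynamic limit \cite{OAI1} and
Bogoliubov's depletion formula \cite{OAI2}.

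Those results do not reach the limit $k\to0$ at fixed density. An energy estimate with any positive
error per unit volume leaves room for a small jump in the density, and it does not bound a second
derivative such as $\chi$. The excitation spectrum has been found in the mean-field regime \cite{Se},
in the Gross--Pitaevskii regime \cite{BBCS}, and in boxes that grow slowly with the density
\cite{DN}. In all these cases the small parameter limits the wavelength. The infrared problem has
also been studied order by order with the renormalization group \cite{Be}. Inequalities like
\eqref{eq:GD} are known as Gaussian domination and are usually derived from reflection positivity in
space \cite{DLS}, which is not available here. We do not know of an earlier bound of this kind for a
one-component Bose gas in $\R^3$ with short range forces.

The main new tool is a pair of exact martingale identities for a signed cloud of test particles
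(Lemma~\ref{lem:mart}). Because of Bose statistics, the cloud can be steered without changing any
expectation that is linear in it, and the steering has a positive cost at second order. This gives a
variance inequality in the spirit of Brascamp and Lieb \cite{BL}. It also shows that the kernel
$\Psi(X+x+y)$ has only one positive eigenvalue, which is a continuum form of the Lorentzian property
of Br\"and\'en and Huh \cite{BH}. Related properties are known for exclusion processes \cite{BBL} and
for quantum spin systems \cite{WBGL,RT}.

The variance inequality contains a weight, which compares the amplitude for adding two particles at
one point with that for adding one. We bound this weight by moving particles along random paths. The
idea of averaging a likelihood over paths that rarely meet comes from \cite{BPP,PS,AMMSS,GaS}. It was
applied to the Bose gas in \cite{OAI1}, together with joint bounds on nearly empty cells like our
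Corollary~\ref{cor:sparse}. We prove the versions that we need. The last step uses standard sum rule
inequalities \cite{PiS}.

\paragraph{Notation.}
On $\Lambda$, $|x|$ is the distance to the origin. We put $P=(1-\Delta)^2$, so that $Pw=\delta_0$.
The unit box centered at an integer point $j$ is $B_j$, and $\|h\|_x$ is the $H^4$ norm of $h$ on the
open cube of side $3$ centered at $x$. We write $D_xf(X)=f(X+x)-f(X)$. Positive constants $c,C$ depend
only on $F$ unless we say otherwise. The symbol $o(1)$ denotes a quantity that tends to zero as
$n\to\infty$, uniformly in $\mu$, $\lambda$ and $L$.

\paragraph{Organization of the paper.}
Section~\ref{sec:reduction} states two estimates and derives \eqref{eq:GD} and
Theorem~\ref{thm:zero} from them. Section~\ref{sec:local} shows that the interaction of two added
particles is a positive quadratic form. Section~\ref{sec:test} introduces the test particles and
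proves the first estimate. Section~\ref{sec:numbers} controls local particle numbers, and
Section~\ref{sec:chain} uses this to prove the second estimate. We obtain \eqref{eq:S} in
Section~\ref{sec:S}. The random paths are constructed in the appendix.

\section{Reduction to two estimates}\label{sec:reduction}

To prove uniqueness we need to perturb the interaction slightly. A \emph{local observable} is a
function
\[
 \cO(X)=e^{-X(h)}\,b\big(X(\widetilde w)\big),\qquad 0\le h\in C_c^\infty(\R^3),\quad
 b\in C_c^\infty(\R),\quad\widetilde w(x)=e^{-\sqrt{1+|x|^2}} .
\]
Let $\overline\cO$ be the integral of all its translates over $\Lambda$. From here to the end of
Section~\ref{sec:chain} we allow $U$ to be replaced by $U+s\overline\cO$ with $|s|\le s_0$. The small
number $s_0>0$ may depend on $\cO$ and on all parameters except $\mu,\lambda,L$. All estimates are
uniform in $s$.

For a positive function $\Phi$ on configurations and a given $X$, define
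\begin{equation}\label{eq:uMR}
 u(x)=\frac{\Phi(X+x)}{\Phi(X)},\qquad M(x,y)=\frac{\Phi(X+x+y)}{\Phi(X)},\qquad
 R(x,y)=\frac{M(x,y)}{u(x)u(y)} .
\end{equation}
If no $\Phi$ is specified, we mean $\Phi=\Psi$. The local coupling constant is
\begin{equation}
 \alpha(x)=gF''\big(\nu(x)/n\big),\qquad\alpha_j=\min_{B_j}\alpha .
\end{equation}

\begin{theorem}[Weighted response bound]\label{thm:response}
Let $\ell$ be large, $\eps\le c\beta/\ell$, $n\ge\ell$ and $\lambda\in(0,1]$. If $f=X(h)$ with
$h\in H^4(\Lambda)$, or if $f=\overline\cO$, then
\begin{equation}\label{eq:response}
 \chi(f)\le\av{\mathcal W},\qquad\text{where}\quad
 \mathcal W=\sum_j\frac{\|PDf\|^2_{L^2(B_j)}+C\ell^{-1}\|Df\|_j^2}{\alpha_j\,R(j,j)} .
\end{equation}
\end{theorem}

\begin{theorem}[The weight]\label{thm:weight}
Fix $\eta>0$, and fix $\ell,\beta,\eps$ as in Theorem~\ref{thm:response}. If $n$ is large enough, then
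for each $\lambda\in(0,1]$ there is an $L_0$ such that, for $L\ge L_0$ and all $\mu$ and $s$,
\begin{equation}
 \Big\langle\frac1{\alpha_0R(0,0)}\Big\rangle\le\frac{1+\eta}g,\qquad|\rho/\rho_\mu-1|\le\eta .
\end{equation}
\end{theorem}

In the deductions below we apply Theorem~\ref{thm:weight} with a smaller value of $\eta$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
For $f=X(h)$ we have $Df=h$. Use translation invariance and $\sum_j\|h\|_j^2\le C\|Ph\|_2^2$ in
\eqref{eq:response}. The result is $\chi(f)\le(1+\eta)\|Ph\|_2^2/g$, which is \eqref{eq:GD}.
\end{proof}

We will often use the ground state representation. With $X'=X-z+y$, it reads
\begin{align}
 \cE(G)&:=\av{G\Psi,(H-E)G\Psi}
 =\Big\langle\sum_{z\in X}|\nabla_zG|^2\Big\rangle
 +\lambda\iint\Psi(X)\Psi(X+x)(D_xG)^2\,dx\,dX\nonumber\\
 &\qquad+\frac\beta2\int\sum_{z\in X}\int J(z-y)\Psi(X)\Psi(X')\big(G(X')-G(X)\big)^2dy\,dX .
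 \label{eq:dirichlet}
\end{align}
Since $\int\Psi(X+x)^2dX=\rho$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:fsum}
 \cE\big(X(h)\big)\le\rho\av{h,Th}+\lambda\sqrt\rho\,\|h\|_2^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
In this proof constants may depend on everything except $\lambda$, $L$ and $s$. Write $E(\lambda,s)$
for the ground state energy. All states that occur have density at most $C$, and
$\pm\int(a_x+a_x^*)\le N+L^3$. Hence the field changes their energies by at most $C\lambda L^3$.

By \eqref{eq:GD} with $h=1$, the function $-E(\lambda,0)/L^3-(1+\eta)\mu^2/(2g)$ is concave in $\mu$
for $L\ge L_0(\lambda)$. Let $L\to\infty$ and then $\lambda\to0$. We find that
$p-(1+\eta)\mu^2/(2g)$ is concave. Since $p$ is convex, this proves (i).

For a local observable we have $\|D\overline\cO\|_j\le C$. The two theorems therefore give
$\chi(\overline\cO)\le CL^3$ for all $|s|\le s_0$. Thus
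\[
 E(\lambda,s)\ge E(\lambda,0)+sL^3\av\cO_{L,\lambda}-Cs^2L^3,
\]
where $\av{\,\cdot\,}_{L,\lambda}$ is the ground state at $s=0$. Use a minimizing sequence
$\Gamma_L$ as trial states on the left, with $s=\pm\sqrt\lambda$. For small $\lambda$ this gives
\begin{equation}\label{eq:unique}
 \limsup_{L\to\infty}\big|\Gamma_L(\cO)-\av\cO_{L,\lambda}\big|\le C\sqrt\lambda .
\end{equation}
The densities are bounded, so the point processes are tight. For the same reason, the expectation of
$e^{-X(h)}$ is approximated by that of a local observable, uniformly in $L$, when $b$ tends to $1$.
Choose a subsequence along which one minimizing sequence converges. By \eqref{eq:unique} the Laplace
functionals of all the others have the same limit.

By a diagonal argument, $\av{\,\cdot\,}_{L,\lambda_L}$ also has this limit if $\lambda_L\to0$ slowly
enough. In that state $(\Var f)^2\le\cE(f)\chi(f)/2$ by the spectral theorem. Insert \eqref{eq:GD} and
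\eqref{eq:fsum}. Since the variance is lower semicontinuous under convergence in law, we obtain
\eqref{eq:hyper}.
\end{proof}

\section{The interaction of two added particles}\label{sec:local}

Define $V(x)=D_xU(X)$ and $v_X(x,y)=D_xD_yU(X)$. The goal of this section is to show that the
pointwise product $v_XM$ is a positive definite kernel for every $X$.

\subsection{Local norms}
For a kernel $A$, let $\|A\|_{x,y}$ be its norm as a bilinear form on the duals of the two spaces
$H^4$ that define $\|\cdot\|_x$ and $\|\cdot\|_y$. Pointwise products satisfy
$\|AA'\|_{x,y}\le C\|A\|_{x,y}\|A'\|_{x,y}$. Indeed, restriction to the diagonal is a bounded map
$\iota$ from the Hilbert tensor product $H^4\otimes H^4$ to $H^4$. To see this, extend to $\R^3$ and
use the Cauchy--Schwarz inequality with
$\int(1+p^2)^{-4}(1+|k-p|^2)^{-4}dp\le C(1+k^2)^{-4}$. The form $AA'$ is $A\otimes A'$ composed with
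$\iota^*$ in both arguments, which gives the claim. We multiply the norm by a constant so that it is
submultiplicative.

\begin{lemma}\label{lem:U}
For every $X$,
\begin{equation}\label{eq:V}
 \|V\|_x\le C\eps,\qquad\big|V-\eps\,w*F'(\nu/n)\big|\le Cg,\qquad
 \|v_X\|_{x,y}\le Cg\,e^{-|x-y|/2}.
\end{equation}
Moreover $v_X=\sum_lv_l$, where $v_l(x,y)=\int_{B_l}\alpha(z)w(x-z)w(y-z)\,dz+e_l(x,y)$ and
\begin{equation}\label{eq:vl}
 \|v_l\|_{x,y}+n\|e_l\|_{x,y}\le C\alpha_l\,e^{-|x-l|-|y-l|}.
\end{equation}
\end{lemma}

\begin{proof}
Since $|\nabla\nu|\le\nu$, Assumption~\ref{ass:F} gives
\begin{equation}\label{eq:alpha}
 |\nabla\log\alpha|\le\tfrac32 .
\end{equation}
For $m\in\Z$ put $w_m=we^{imw}$. We claim that, for $\psi$ supported in $B_l$,
\begin{equation}\label{eq:wm}
 \|w_m*\psi\|_x\le C(1+|m|)^4e^{-|x-l|}\|\psi\|_2 .
\end{equation}
If $|x-l|\ge10$, differentiate under the integral. Otherwise, expand $w_m$ to first order in
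$w-w(0)$. The remainder has derivatives of order $j\le4$ that are $O((1+|m|)^4|z|^{2-j})$ near the
origin, and these are integrable. As $Pw=\delta_0$, it follows that $Pw_m$ is a measure of total
variation at most $C(1+|m|)^4$. This proves \eqref{eq:wm}.

First let $s=0$. With $p=w(x-z)$ and $q=w(y-z)$, both in $[0,1]$, we have
\[
 v_X(x,y)=\int pq\,g\int_0^1\!\!\int_0^1F''\Big(\frac{\nu(z)+tp+t'q}n\Big)dt\,dt'\,dz
 =:\int pq\,\alpha(z)\big(1+b_z(p,q)\big)dz .
\]
All higher derivatives of $F$ are bounded by multiples of $F''$. So $b_z$ and each of its
derivatives are $O(1/n)$ on $[0,1]^2$. Extend $b_z$ to a smooth $2\pi$-periodic function. Its Fourier
coefficients are at most $Cn^{-1}(1+|m|)^{-6}(1+|m'|)^{-6}$. Applying \eqref{eq:wm} to each term of
the Fourier series gives \eqref{eq:vl}. Summing over $l$ gives the last bound in \eqref{eq:V}. The
other two follow in the same way from
$V(x)=\eps\int p\int_0^1F'((\nu(z)+tp)/n)\,dt\,dz-v(0)/2$, because $F'$ is bounded.

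Finally, $D_x\cO$ and $D_xD_y\cO$ are smooth, with derivatives that are $O(e^{-|x|})$ and
$O(e^{-|x|-|y|})$. They vanish unless $\nu(0)$ is below a constant depending on $\cO$, and in that
case $\alpha_0/g$ is bounded below. So for small $s_0$ the perturbation can be included in $V$ and in
the $e_l$.
\end{proof}

\subsection{Slow variation of the wave function}
Let $\Phi_t=e^{-tH}\one$, where $\one$ is the constant function on configurations. In this subsection
and the next we also allow $-\Delta$ in \eqref{eq:T} to be replaced by the bounded operator
$\vartheta^{-1}(1-e^{\vartheta\Delta})$ with $\vartheta>0$. The estimates do not depend on
$\vartheta$.

By the Feynman--Kac formula, $(e^{-tH}G)(X)$ is an integral over histories $(X_{t'})_{t'\le t}$ that
start at $X$. Each particle follows an independent path of the process generated by $-T$. The jumps
produced by $J$ are called \emph{long jumps}. A particle may be removed, with weight $\lambda\,dt'$,
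and a new one may be inserted, with weight $\lambda\,dx\,dt'$. The integrand is
$G(X_t)\exp(-\int_0^t(U-\mu N))$. For positive $G$, normalizing this measure gives a Markov process,
the Doob transform.

\begin{lemma}\label{lem:harnack}
Let $\eps\le c\beta/\ell$ and $\Phi=\Phi_t$. For every $X$,
\begin{gather}
 \lambda\le u\le(1+t)e^t,\qquad|\nabla_z\log\Phi(X)|\le2/\ell\quad(z\in X),\label{eq:lip}\\
 \|u/u(x)-1\|_x\le C/\ell,\qquad\|M/M(x,y)-1\|_{x,y}\le C/\ell.\label{eq:flat}
\end{gather}
\end{lemma}

\begin{proof}
We have $|V-\mu|\le1$. Given the history of the other particles, the total weight of one added
particle is therefore between $e^{-t}+\lambda(1-e^{-t})\ge\lambda$ and $(1+t)e^t$.

Fix $z\in X$. Let $\sigma$ be the first time at which this particle makes a long jump or is removed,
with $\sigma=t$ if neither happens. Translate its path on $[0,\sigma)$ by a vector $\xi$. This
multiplies the weight of the history by
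\begin{equation}\label{eq:shift}
 \frac{J(y-\xi)}{J(y)}\exp\Big(-\int_0^\sigma\big[U(\text{translated})-U(X_{t'})\big]dt'\Big).
\end{equation}
Here $y$ is the increment of the long jump, and the first factor is absent if there is no such jump.
Differentiating at $\xi=0$ and using $|\nabla J|\le J/\ell$ and \eqref{eq:V}, we get
\[
 |\nabla_z\log\Phi_t|\le\ell^{-1}+C\eps\,\E\sigma .
\]
Suppose that the gradient bound in \eqref{eq:lip} holds up to time $t_1$, as it does for $t_1=0$, and
let $t\le t_1+1/\beta$. At times $t'\ge1/\beta$ the particle makes long jumps at the rate
\[
 \beta\int J(y)\frac{\Phi_{t-t'}(X_{t'}\text{ with the particle moved by }y)}{\Phi_{t-t'}(X_{t'})}\,dy
 \ge\beta\int J(y)e^{-2|y|/\ell}dy\ge c\beta .
\]
Hence $\E\sigma\le C/\beta$, and the bound extends to $t$. By induction it holds for all $t$, and then
$\mathbb P(\sigma>t')\le e^{-c\beta t'}$.

Now start from $X+x+y$ and translate the two added particles by $\xi$ and $\xi'$. Then
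$M(x+\xi,y+\xi')/M(x,y)$ is the expectation of a factor like \eqref{eq:shift}, which we view as a
kernel in $(\xi,\xi')$. In the norm $\|\cdot\|_{0,0}$, each of the two ratios of values of $J$ is
within $C/\ell$ of $1$. The exponent has norm at most $C\eps(\sigma+\sigma')$ by \eqref{eq:V}. So the
norm in \eqref{eq:flat} is at most $(1+C/\ell)\,\E e^{C\eps(\sigma+\sigma')}-1\le C/\ell$. The bound
for $u$ is proved in the same way.
\end{proof}

For the original kinetic energy, $e^{tE}\Phi_t$ converges in norm to a positive multiple of $\Psi$. By
\eqref{eq:lip} the convergence is uniform on each sector. Thus $u\ge\lambda$ and the gradient bound
also hold for $\Psi$. Since $R(x,x)$ is the value of $u(x)$ at $X+x$ divided by its value at $X$, we
have for $\Phi_t$ and for $\Psi$ the crude bound
\begin{equation}\label{eq:crude}
 1/R(x,x)\le u(x)/\lambda .
\end{equation}

\subsection{Positivity}
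\begin{lemma}\label{lem:positive}
Let $\Phi=\Phi_t$, with parameters as in Theorem~\ref{thm:response}. For every $X$ and every finite
signed measure $\phi$ on $\Lambda$,
\begin{equation}
 \iint v_X(x,y)M(x,y)\,\phi(dx)\phi(dy)\ge\Big(1-\frac C\ell\Big)
 \sum_j\alpha_jM(j,j)\,\|w*\phi\|^2_{L^2(B_j)} .
\end{equation}
\end{lemma}

\begin{proof}
Put $\psi=w*\phi$ and $\omega_j=\alpha_jM(j,j)$. If $v_lM$ is replaced by $M(l,l)(v_l-e_l)$ for
every $l$, the left side becomes at least $\sum_l\omega_l\|\psi\|_{L^2(B_l)}^2$. We estimate the
error. For large $\ell$, Lemma~\ref{lem:harnack} gives
$\|M/M(l,l)-1\|_{i,j}\le C\ell^{-1}e^{0.1(|i-l|+|j-l|)}$. So by \eqref{eq:vl}
\[
 \big\|v_lM-M(l,l)(v_l-e_l)\big\|_{i,j}\le C\ell^{-1}\omega_l\,e^{-0.9(|i-l|+|j-l|)} .
\]
Take a smooth partition of unity $(\theta_j)$ by translates of one function, with $\theta_j$
supported in the cube of side $3$ around $j$. Let $\psi_j$ be the $L^2$ norm of $\psi$ on this cube.
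Then $|\phi(\theta_jh)|=|\int\psi P(\theta_jh)|\le C\psi_j\|h\|_j$. By \eqref{eq:alpha} and
\eqref{eq:lip} we have $\omega_l\le C\omega_je^{1.6|j-l|}$. The total error is therefore at most
\[
 \frac C\ell\sum_l\Big(\sum_je^{-0.1|j-l|}\sqrt{\omega_j}\,\psi_j\Big)^2
 \le\frac C\ell\sum_j\omega_j\|\psi\|_{L^2(B_j)}^2 .\qedhere
\]
\end{proof}

\section{Test particles}\label{sec:test}

\subsection{Two identities}
Fix $\vartheta>0$ and a final time $\tau\ge1$. With the bounded kinetic energy, $H$ generates a pure
jump process. To treat all jumps in the same way, we add an extra point $*$ to $\Lambda$, with the
convention $X\pm*=X$. Write $Th(z)=\int\mathsf j(z-y)(h(z)-h(y))\,dy$, and put
\[
 r(z,dy)=\mathsf j(z-y)\,dy+\lambda\delta_*(dy)\quad(z\in\Lambda),\qquad r(*,dy)=\lambda\,dy .
\]
In this section sums over $z$ run over the particles of $X$ and the point $*$. Then
\[
 (HG)(X)=\mathcal U(X)G(X)-\sum_z\int r(z,dy)\,G(X-z+y)
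\]
for a function $\mathcal U$. Let $(X_t)_{t\le\tau}$ be the Doob transform with final value $\one$ and
a fixed initial configuration. It jumps from $X$ to $X-z+y$ at the rate
$r(z,dy)\Phi_{\tau-t}(X-z+y)/\Phi_{\tau-t}(X)$. We write $u_t,M_t$ for \eqref{eq:uMR} with
$\Phi=\Phi_{\tau-t}$ and $X=X_t$.

For a function $h$ on $\Lambda\cup\{*\}$, set
\[
 \fh h(x)=(T+V-\mu)h(x)-\lambda h(*)\quad(x\in\Lambda),\qquad\fh h(*)=0 .
\]
Put $v_X=0$ if one of its arguments is $*$. The definition of $H$ gives
\begin{align}
 (HG)(X+x)&=\big(HG(\cdot+x)\big)(X)+\fh_xG(X+x),\label{eq:one}\\
 (HG)(X+x+y)&=\big(HG(\cdot+x+y)\big)(X)+\big(\fh_x+\fh_y+v_X(x,y)\big)G(X+x+y).\label{eq:two}
\end{align}

The test particles are described by a finite signed measure $\phi_t$ on $\Lambda\cup\{*\}$. It is
steered by a predictable real \emph{control} $\gamma_t(z,y)$. At a jump $z\to y$ of the gas, we add
$\gamma_t(z,y)\delta_z$ to $\phi$. Between jumps,
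\begin{equation}\label{eq:phi}
 \frac d{dt}\phi_t(h)=-\phi_t(\fh h)-\sum_z\int r(z,dy)\,\gamma_t(z,y)h(y).
\end{equation}

There is no difficulty with integrability. In this paragraph only, constants may depend on all
parameters. Our controls satisfy $|\gamma|\le C(1+N+\|\phi\|)$, with the total variation norm. So
$\sup_t\|\phi_t\|\le e^{C(1+\text{number of jumps})}$. By \eqref{eq:lip} the insertion rate and the
jump rate of each particle are bounded. Hence the number of jumps has all exponential moments, and
all local martingales below are square integrable martingales.

\begin{lemma}\label{lem:mart}
The following hold for every such control.

\emph{(a)} If $\partial_tG_t=HG_t$ and $G_t/\Phi_{\tau-t}=O(1+N)$, then
$\int\phi_t(dx)\,G_t(X_t+x)/\Phi_{\tau-t}(X_t)$ is a martingale. In particular $A_t=\phi_t(u_t)$ is
a martingale.

\emph{(b)} Let $Q_t=\iint M_t(x,y)\phi_t(dx)\phi_t(dy)$. Then $Q_t-\int_0^t\mathsf d_{t'}\,dt'$ is a
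martingale, where
\begin{equation}\label{eq:diss}
 \mathsf d_t=\iint v_{X_t}M_t\,d\phi_t\,d\phi_t+\sum_z\int r(z,dy)\,\gamma_t(z,y)^2M_t(z,y)\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
For a function $\Xi_t(X,\phi)$, the drift of $\Xi_t(X_t,\phi_t)/\Phi_{\tau-t}(X_t)$ is
$1/\Phi_{\tau-t}$ times
\[
 \dot\Xi-\mathcal U\,\Xi+\sum_z\int r(z,dy)\,\Xi\big(X-z+y,\phi+\gamma(z,y)\delta_z\big).
\]
Here $\dot\Xi$ is the total time derivative between jumps. We abbreviate $\int\phi(dx)G(X+x)$ by
$G(X+\phi)$.

For (a) take $\Xi=G_t(X+\phi)$. The terms without $\gamma$ cancel by \eqref{eq:one}. For each pair
$(z,y)$, the jump contributes $\gamma\,G((X-z+y)+z)$ and \eqref{eq:phi} contributes
$-\gamma\,G(X+y)$. These cancel, because the two configurations are the same. This is where Bose
statistics enters.

For (b) take $\Xi=\Phi(X+\phi+\phi)$ with $\Phi=\Phi_{\tau-t}$. By \eqref{eq:two}, the terms without
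$\gamma$ give the first term in \eqref{eq:diss}. The jump contributes
$2\gamma\,\Phi(X+y+\phi)+\gamma^2\Phi(X+y+z)$, and \eqref{eq:phi} contributes
$-2\gamma\,\Phi(X+y+\phi)$. What remains is the second term in \eqref{eq:diss}. The first term is
non-negative by Lemma~\ref{lem:positive}.
\end{proof}

\subsection{Three choices of the control}
Since $\Phi_0=\one$, we have $Q_\tau=A_\tau^2$. Therefore
\begin{equation}\label{eq:balance}
 \E A_\tau^2=Q_0+\E\int_0^\tau\mathsf d_t\,dt .
\end{equation}
The jump of $A$ at a move $z\to y$ is an affine function of $\gamma(z,y)$. Its slope is a value of
$u$ and is at least $\lambda$. So we can prescribe the jumps of $A$. Two martingales of finite
variation with the same jumps differ by a constant, so we can prescribe $A-A_0$.

\begin{lemma}\label{lem:three}
Let $K=1-R$, computed with $\Phi=\Phi_\tau$ at an arbitrary configuration.

\emph{(a)} The kernel $K$ is positive semidefinite on $\Lambda$. In particular $R(x,x)\le1$.

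\emph{(b)} Every bounded probability density $\zeta$ on $\Lambda$ satisfies
\begin{equation}\label{eq:far}
 \av{\zeta,K\zeta}\le\frac{C\|\zeta\|_\infty}{\lambda^2}
 \Big(1+\int_0^1\av{e^{-tT}\zeta,u^2}\,dt\Big).
\end{equation}

\emph{(c)} Let $f$ be as in Theorem~\ref{thm:response}, and let $\mathcal W_t$ be the function
$\mathcal W$ computed with $\Phi_t$. Then $\cI=\int_0^\tau f(X_t)\,dt$ satisfies
\begin{equation}\label{eq:var}
 \Var\cI\le\E\int_0^\tau\mathcal W_{\tau-t}(X_t)\,dt .
\end{equation}
\end{lemma}

\begin{proof}
(a) Start from any $\phi_0$ and keep $A$ constant. Then \eqref{eq:balance} gives $A_0^2\ge Q_0$. This
says that $K$ is non-negative on the measure $u\phi_0$.

(b) Start from the density $\phi_0=\zeta/u$. Let $\widetilde\phi_t$ solve
$\partial_t\widetilde\phi=-(T+V-\mu)\widetilde\phi$ on $\Lambda$ with the same initial value. Then
$0\le\widetilde\phi_t\le C\lambda^{-1}e^{-tT}\zeta$ for $t\le1$. Also
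$\E\int\widetilde\phi_tu_t\le A_0=1$, by Lemma~\ref{lem:mart}(a) with zero control.

Now choose $\gamma_t(*,y)=\widetilde\phi_t(y)/\lambda$, and $\gamma=0$ otherwise. The restriction of
$\phi_t$ to $\Lambda$ is then $(1-t)\widetilde\phi_t$. So $\phi_1$ is a multiple of $\delta_*$, and
$Q_1=A_1^2$. Hence
\[
 \av{\zeta,K\zeta}=A_0^2-Q_0\le\E Q_1-Q_0=\E\int_0^1\mathsf d_t\,dt .
\]
The control term in $\mathsf d_t$ is $\lambda^{-1}\int\widetilde\phi_t^2u_t$, and its expectation is
at most $C\lambda^{-2}\|\zeta\|_\infty$. By \eqref{eq:V} and \eqref{eq:lip}, the other term is at most
$C\lambda^{-2}\|\zeta\|_\infty\int(e^{-tT}\zeta)(x)M_t(x,x)\,dx$. In the Feynman--Kac formula for
$M_0(x,x)$, keep only the histories in which both added particles are present at time $t$ and within
distance $C$ of $x$. With \eqref{eq:lip} this gives $\E M_t(x,x)\le CM_0(x,x)\le Cu(x)^2$, and
\eqref{eq:far} follows.

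(c) Start from $\phi_0=0$, and choose the control so that $A_t$ is the conditional expectation of
$\cI-\E\cI$ given the history up to time $t$. By \eqref{eq:balance},
\begin{equation}\label{eq:var1}
 \Var\cI=\E\int_0^\tau\mathsf d_t\,dt .
\end{equation}
Fix $t$ and apply Lemma~\ref{lem:mart}(a) on $[0,t]$ to $G_{t'}=e^{-(t-t')H}(f\Phi_{\tau-t})$. Since
$\phi_0=0$, we get $\E\int\phi_t(dx)u_t(x)f(X_t+x)=0$. Therefore
\begin{equation}\label{eq:var2}
 \Var\cI=\E[A_\tau\cI]=\E\int_0^\tau A_tf(X_t)\,dt=-\E\int_0^\tau\phi_t(u_tDf)\,dt .
\end{equation}
Only the restriction of $\phi_t$ to $\Lambda$ contributes here, and
$\phi_t(u_tDf)=\int(w*\phi_t)\,P(u_tDf)$. By \eqref{eq:flat},
\[
 \|P(u_tDf)\|_{L^2(B_j)}\le u_t(j)\big(\|PDf\|_{L^2(B_j)}+C\ell^{-1}\|Df\|_j\big).
\]
The Cauchy--Schwarz inequality and Lemma~\ref{lem:positive} now give
$|\phi_t(u_tDf)|^2\le\mathsf d_t\,\mathcal W_{\tau-t}(X_t)$. Together with \eqref{eq:var1} and
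\eqref{eq:var2}, this proves \eqref{eq:var}.
\end{proof}

\subsection{Passing to the ground state}
\begin{proof}[Proof of Theorem~\ref{thm:response}]
Here $L$ and $\lambda$ are fixed, and constants may depend on them. We first let $\vartheta\to0$. The
process generated by $\vartheta^{-1}(e^{\vartheta\Delta}-1)$ is a Brownian motion whose clock is
$\vartheta$ times a Poisson process of rate $1/\vartheta$. This clock converges uniformly in
probability to the true time. Since $|U|\le C(1+N)$, dominated convergence applies in the
Feynman--Kac formula. Thus $\Phi_t$ converges, and by \eqref{eq:lip} it does so uniformly on each
sector. Both sides of \eqref{eq:var} converge as well. So Lemma~\ref{lem:three} holds for the original
$T$.

Next let $\tau\to\infty$, starting from the empty configuration. We have
$\Var\cI=\partial_\theta^2\log(e^{-\tau(H+\theta f)}\one)(\emptyset)$ at $\theta=0$. Since $E$ is
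simple and isolated, $\tau^{-1}\Var\cI\to\chi(f)$. With $\Omega$ the vacuum vector,
\[
 \E\,\mathcal W_{\tau-t}(X_t)=\frac{\av{e^{-tH}\Omega,\mathcal W_{\tau-t}\Phi_{\tau-t}}}
 {\av{\Omega,\Phi_\tau}} .
\]
By \eqref{eq:crude} and \eqref{eq:lip}, $\mathcal W_t\Phi_t\le C(1+N)^2\int a_x\Phi_t\,dx$. All the
operators $N^pe^{-H}$ are bounded. Indeed, the kernel of $e^{-H}$ increases if $U-\mu N$ is replaced
by $\eps N-C$, and then the field can be removed by a Weyl transformation. Hence
$e^{tE}\mathcal W_t\Phi_t$ is bounded in norm and converges to $\av{\Psi,\one}\mathcal W\Psi$. It
follows that $\tau^{-1}$ times the right side of \eqref{eq:var} tends to $\av{\mathcal W}$.
\end{proof}

The same limits show that parts (a) and (b) of Lemma~\ref{lem:three} hold for $\Phi=\Psi$.

\section{Local particle numbers}\label{sec:numbers}

From now on constants may also depend on $\ell$, $\beta$ and $\eps$. They do not depend on
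$n,\mu,\lambda,L,s$, and $n$ is assumed large. We use $C_0$ for absolute constants. Let $\kappa$ be a
small absolute multiple of $\sqrt\eps$. In particular $\kappa\ell\le1/2$.

\begin{lemma}\label{lem:exp}
There is a constant $\theta_0>0$ such that, whenever $0<W\le1$ and $|\nabla W|\le\kappa W$,
\begin{equation}
 \av{e^{\theta_0X(W)}}\le e^{Cn\int W},\qquad\av{e^{-\theta_0X(W)}}\le e^{-cn\int W}.
\end{equation}
\end{lemma}

\begin{proof}
We first prove the operator inequalities
\begin{equation}\label{eq:opineq}
 cn\int W-C(H-E)\le X(W)\le Cn\int W+C(H-E).
\end{equation}
Let $\widetilde\Psi$ be the ground state of $\widetilde H=H+\theta X(W)$, where $\theta$ is $\eps/8$
or $-\eps$. Let $\widetilde E$ be its energy and $y$ the expectation of $X(W)$ in it. Using it as a
trial state for $H$ gives $\widetilde H\ge\widetilde E\ge E+\theta y$. So it is enough to show that
$y\ge cn\int W$ in the first case and $y\le Cn\int W$ in the second.

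On functions of $(x,X)$ consider
\[
 \mathcal K=\widetilde H-\widetilde E+T_x+V(x)+\theta W(x)-\mu .
\]
By \eqref{eq:one}, $\psi(x,X)=\widetilde\Psi(X+x)$ satisfies $\mathcal K\psi=\lambda\widetilde\Psi$.
Pairing this with the positive ground state of $\mathcal K$ shows that $\mathcal K\ge0$.

Let $\theta=\eps/8$, and test $\mathcal K\ge0$ on $\sqrt{W(x)}\,\widetilde\Psi(X)$. By \eqref{eq:V}
we have $V\le g\,w*\nu+Cg$, and $w*w*W\le2W$. Hence
\[
 2gy\ge(\mu-\theta-C_0\kappa^2-Cg)\int W\ge\frac\eps4\int W .
\]

Let $\theta=-\eps$, and pair the equation for $\psi$ with $W(x)\psi$. The term
$\widetilde H-\widetilde E$ is non-negative. The IMS formula gives
$\av{W\psi,T_x\psi}\ge-C_0\kappa^2\av{\psi,W\psi}$. So
\[
 \av{\psi,W(V-4\eps)\psi}\le\Big(y\int W\Big)^{1/2}.
\]
By \eqref{eq:V} we always have $V\ge-\eps$. Since $F'(\infty)\ge6$, we have $V(x)\ge5\eps$ if the unit
box of $x$ contains more than $Cn$ particles. The particles in the other boxes contribute at most
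$Cn\int W$ to $X(W)$. Thus $\eps y\le Cn\int W+(y\int W)^{1/2}$, and \eqref{eq:opineq} follows.

Now let $G=\exp(\frac\theta2\min\{X(W),A\})$ with $|\theta|\le1$. In the last two terms of
\eqref{eq:dirichlet}, use $(G-G')^2\le CGG'(\log G-\log G')^2$. Then use
$2\Psi G\Psi'G'\le(\Psi G)^2+(\Psi'G')^2$ and $J*W\le CW$. This gives
\[
 \cE(G)\le C\theta^2\Big\langle\Big(X(W)+\int W\Big)G^2\Big\rangle .
\]
Apply \eqref{eq:opineq} to $G\Psi$. For $|\theta|\le\theta_0$ we find that $\av{X(W)G^2}/\av{G^2}$
lies between $cn\int W$ and $Cn\int W$. Integrate $\partial_\theta\log\av{G^2}$ from $0$ to
$\pm\theta_0$. For negative $\theta$ we take $A=\infty$, and for positive $\theta$ we let
$A\to\infty$ at the end.
\end{proof}

\begin{corollary}\label{cor:sparse}
There are constants $b$ and $c_1$ with the following property. If $\mathcal S$ is a union of $q$
disjoint cubes of side $b$, then the probability that $\mathcal S$ contains fewer than $c_1nq$
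particles is at most $e^{-c_1nq}$.
\end{corollary}

\begin{proof}
Let $W=e^{-\kappa d}$, where $d$ is the distance to the set of centers. For $b\ge1/\kappa$ we have
$cq\le\int W\le\int\sqrt W\le Cq$, with constants independent of $b$. Also
$X(W)\le X(\one_{\mathcal S})+e^{-\kappa b/4}X(\sqrt W)$. On the event in question, either
$X(W)\le2c_1nq$ or $X(\sqrt W)\ge c_1e^{\kappa b/4}nq$. Apply Lemma~\ref{lem:exp} and Markov's
inequality, choosing first $c_1$ small and then $b$ large.
\end{proof}

\begin{lemma}[Mean-field behavior]\label{lem:mf}
The kinetic energy per unit volume is $O(\sqrt n)$. In every $L^p(\Psi^2dX)$ with $p<\infty$,
\begin{equation}\label{eq:lln}
 g/\alpha_0=1+o(1),\qquad\frac{X(h)}n=\frac\mu\eps\int h+o(1),
\end{equation}
uniformly over functions with $|h|+|\nabla h|\le e^{-|x|/2}$. In particular
$\rho/\rho_\mu=1+o(1)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:exp}, all moments of $X(e^{-\kappa|\cdot|})/n$ are bounded, and so $\rho\le Cn$. Put
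$t_0=\mu/\eps$. The function \eqref{eq:U} is at most $\sum_{i<j}v(x_i-x_j)$. A coherent state of
density $\rho_\mu$ therefore shows that $E/L^3\le-\eps nt_0^2/2+1$. In the ground state, the field
contributes at least $-2\sqrt\rho$ per unit volume. Hence
\[
 L^{-3}\Big\langle\sum_zT_z\Big\rangle+\eps n\Big\langle F\Big(\frac{\nu(0)}n\Big)
 -t_0\frac{\nu(0)}n+\frac{t_0^2}2\Big\rangle\le C\sqrt n .
\]
The function in the second bracket is at least $\frac12\min\{(\nu(0)/n-t_0)^2,1\}$. This proves the
first claim and shows that $\nu(0)/n-t_0\to0$ in probability, hence in every $L^p$.

On $B_0$ we have $\nu\le2.4\,\nu(0)$. Since $2.4\,t_0<t_*$, we get $\alpha_0=g$ with probability
$1-o(1)$. Also $g/\alpha_0\le C(1+\nu(0)/n)^{3/2}$, which gives the first limit in \eqref{eq:lln}.
For $h\in C_c^\infty$ the second limit follows from $X(h)=\int\nu\,Ph$. The stated class of functions
is precompact for the norm $\sup e^{|x|/4}|h|$, so the general case follows by approximation.
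\end{proof}

\section{Two particles at the same point}\label{sec:chain}

In this section we prove Theorem~\ref{thm:weight}. By \eqref{eq:far}, $R(0,y)$ is close to $1$ on
average over distant points $y$. We transfer this to $y=0$ by showing that $M(0,y)^2$ is not much
larger than $M(0,0)M(y,y)$. Fix a large integer $m$. Constants do not depend on $m$, and $n$ is large
depending on $m$.

\subsection{Assigning particles to cells}
A \emph{cell} is a cube of the grid of mesh $b$, and we label cells by $\Z^3$. Let $q_0$ be a large
integer. Let $\mathsf Q_0$ be a cube of $2^{2q_0+6}$ cells per side, centered at the origin, and take
$L$ at least twice its side length. Repeated bisection of $\mathsf Q_0$ down to single cells gives
the dyadic cubes. Such a cube is \emph{sparse} if it contains fewer than $c_1n$ particles per cell.

Suppose that $\mathsf Q_0$ is not sparse. Split it recursively, stopping at a cube if it is a single
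cell or has a sparse child. The \emph{terminal} cubes obtained in this way partition $\mathsf Q_0$,
and none of them is sparse.

Divide each cell into equal small cubes of side between $1/(2m)$ and $1/m$. A \emph{packet} is a set
of $m$ particles in one small cube. For large $n$, a cube that is not sparse contains at least as many
disjoint packets as cells. So we can assign disjoint packets to the cells, each within the terminal
cube of its cell. We do this so that a cell which is not sparse receives a packet inside itself.

\subsection{Moving a particle along a chain}
For $q_0<q\le2q_0$, let $Z(j)\in\R^2$, $0\le j\le2^q$, be the random path of Lemma~\ref{lem:paths}.
The cells $\mathsf c_j=(j,\lfloor Z(j)\rfloor)$ are distinct and lie in $\mathsf Q_0$. They lead from
the origin to the \emph{end cell} $(2^q,0,0)$.

Let $Z'$ be an independent copy, with cells $\mathsf c_j'$, and put $d_j=|Z(j)-Z'(j)|$. Let $r_j$ be
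the largest side, counted in cells, of the terminal cubes that contain
$\mathsf c_j,\mathsf c_{j-1},\mathsf c_j',\mathsf c_{j-1}'$. For $j=0$ the index $-1$ is omitted.
With suitable constants, define
\[
 I=\sum_je^{-cd_j}\ge1,\qquad\Sigma=\sum_jr_j^2\,\one\{r_j\ge2,\ d_j\le Cr_j\}.
\]

\begin{lemma}\label{lem:cross}
Suppose that $\mathsf Q_0$ is not sparse, and that $y$ lies in the small cube of the packet assigned
to the end cell. Then
\begin{equation}\label{eq:cross}
 M(0,y)^2\le\Gamma_q\,M(0,0)M(y,y),\qquad\text{where}\quad
 \Gamma_q=\E_{Z,Z'}\exp\Big(\frac CmI+C\Sigma\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $x=0$ and $Y=X+y+y$. Choose $z_j$ uniformly and independently in the packet of $\mathsf c_j$.
Move one fixed copy of $y$ to $z_{2^q}$, move $z_j$ to $z_{j-1}$ for $j\ge1$, and move $z_0$ to $x$.
Let $\xi=(\xi_z)$ be these displacements. Then $|\xi_y|\le2/m$ and $|\xi_{z_j}|\le Cr_j$. The
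displaced configuration is always $Y^\xi=X+x+y$.

Let $\E_Y$ refer to the Doob transform on $[0,1]$ with final value $\Psi$, started at $Y$. Let
$\sigma_z$ be the time of the first long jump or the removal of $z$, or $1$ if neither occurs. Displace
the path of each $z$ by $(1-t)\xi_z$ for $t<\sigma_z$, and call the new history $X_t^\xi$. By the
Cameron--Martin formula, the weight is multiplied by
\[
 \mathcal L_\xi=e^{-\int_0^1[U(X^\xi_t)-U(X_t)]dt}\prod_z
 e^{\frac12\xi_z\cdot(z(\sigma_z-)-z(0))-\frac14|\xi_z|^2\sigma_z}\,
 \frac{J(y_z-(1-\sigma_z)\xi_z)}{J(y_z)} .
\]
Here $y_z$ is the increment of the long jump, and the last factor is absent if there is none. Thus,
for any function $G\ge0$ of the history,
\begin{equation}\label{eq:CM}
 \Psi(Y)\,\E_Y\big[\mathcal L_\xi\,G(X^\xi)\big]=\Psi(Y^\xi)\,\E_{Y^\xi}G .
\end{equation}
Take $G=1$, average over the chain, and apply the Cauchy--Schwarz inequality for $\E_Y$. With an
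independent second chain $\xi'$, we get
\begin{equation}\label{eq:second}
 \Big(\frac{\Psi(X+x+y)}{\Psi(Y)}\Big)^2\le\E_{\xi,\xi'}\E_Y[\mathcal L_\xi\mathcal L_{\xi'}] .
\end{equation}
We compare $\mathcal L_\xi\mathcal L_{\xi'}$ with $\mathcal L_{\xi+\xi'}$, apply \eqref{eq:CM} to
$\xi+\xi'$, and compare $\Psi(Y^{\xi+\xi'})$ with $\Psi(X+x+x)$. There are two kinds of cost.

\emph{Shared particles.} Call a particle shared if both chains move it. For other particles the
one-particle factors in $\mathcal L_\xi\mathcal L_{\xi'}$ and $\mathcal L_{\xi+\xi'}$ agree. For a
shared particle their ratio is at most $\exp(\frac12|\xi_z||\xi_z'|+2|\xi_z|/\ell)$. As measures,
\[
 Y^{\xi+\xi'}-(X+x+x)=\sum_{z\text{ shared}}
 \big(\delta_{z+\xi_z+\xi_z'}-\delta_{z+\xi_z'}+\delta_z-\delta_{z+\xi_z}\big).
\]
By Kantorovich--Rubinstein duality, these two configurations can be matched with total displacement at
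most $2\sum_{\rm shared}|\xi_z|$. So \eqref{eq:lip} bounds the ratio of the two values of $\Psi$.

The interaction contributes the exponential of the time integral of
\begin{equation}\label{eq:mixed}
 U(X_t^{\xi+\xi'})-U(X_t^\xi)-U(X_t^{\xi'})+U(X_t).
\end{equation}
Setting $\xi_z=0$ for the shared particles changes \eqref{eq:mixed} by at most
$C\sum_{\rm shared}|\xi_z|$. In total, the copy of $y$ costs a factor $e^{C/m}$ and each shared $z_j$
costs $e^{Cr_j^2}$. The particle $z_j$ can be shared only if $\mathsf c_j=\mathsf c_j'$, and then it is
shared with probability $1/m$. Averaging over the choices within the packets gives at most
\[
 e^{C/m}\prod_{j:\,\mathsf c_j=\mathsf c_j'}\big(1+m^{-1}e^{Cr_j^2}\big)\le e^{CI/m+C\Sigma}.
\]

\emph{Interaction between the chains.} After the change just made, the two displacements in
\eqref{eq:mixed} act on disjoint sets of particles. Telescoping writes \eqref{eq:mixed} as a sum over
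pairs, with one particle from each chain. Each pair gives four values of kernels $v_{X'}$, and it
contributes only before both of its times $\sigma_z$.

Give the moved copy of $y$ the index $2^q$. Let $\omega_j$ be the largest distance that a moved
particle of index $j$ reaches from its starting point before its time $\sigma_z$, in the history
$X^{\xi+\xi'}$. After applying \eqref{eq:CM}, the particles follow Brownian motions with drifts of size
at most $4/\ell$ up to these times. So the $\omega_j$ are bounded by independent variables with
uniformly Gaussian tails.

All relevant positions of a particle of index $j$ are within $\varrho_j=C(r_j+\omega_j)$ of its cell.
Since the paths are Lipschitz, the distance $\Delta_{jj'}$ between $\mathsf c_j$ and
$\mathsf c'_{j'}$ is at least $c(d_j+d_{j'}+|j-j'|)-C$. By \eqref{eq:V}, the indices $(j,j')$
contribute at most
\[
 Cg\big(e^{-\Delta_{jj'}/6}+\one\{3\varrho_j>\Delta_{jj'}\}+\one\{3\varrho_{j'}>\Delta_{jj'}\}\big).
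\]
The sum over $j$ and $j'$ is at most
\[
 Cg\Big(I+\sum_j\varrho_j\one\{C\varrho_j>d_j\}\Big)
 \le Cg\Big(I+\Sigma+\sum_j\omega_j\one\{C\omega_j>d_j\}\Big).
\]
A variable $\omega$ with Gaussian tails satisfies
$\E\exp(Cg\,\omega\one\{C\omega>d\})\le\exp(Cge^{-d})$. So this cost has expectation at most
$e^{Cg(I+\Sigma)}$, for every choice within the packets.

Since $g\le1/m$, the right side of \eqref{eq:second} is at most $\Gamma_q\Psi(X+x+x)/\Psi(Y)$. This is
\eqref{eq:cross}.
\end{proof}

\subsection{Averaging over the gas}
\begin{lemma}\label{lem:gamma}
Put $\Gamma_q=1$ if $\mathsf Q_0$ is sparse. Then $\av{\Gamma_q^{3/2}}\le1+C/m$, uniformly in $q$ and
$q_0$.
\end{lemma}

\begin{proof}
Fix $Z$ and $Z'$. Let $\mathcal Q$ be the family of dyadic cubes, of any side $r\ge2$, that contain
one of $\mathsf c_j,\mathsf c_{j-1},\mathsf c_j',\mathsf c_{j-1}'$ for some $j$ with $d_j\le Cr$. This
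family does not depend on $X$. A cube of side $r$ arises from at most $r+1$ indices. Hence $\Sigma$ is
at most $C\sum r^3$, where the sum is over the terminal cubes in $\mathcal Q$.

Terminal cubes are disjoint, and those in $\mathcal Q$ have a sparse child. By
Corollary~\ref{cor:sparse}, the probability that given disjoint cubes all have a sparse child is at
most $\prod8e^{-c_1nr^3/8}$. For large $n$ it follows that
\[
 \av{e^{C\Sigma}}\le\prod_{\mathcal Q}\big(1+8e^{Cr^3-c_1nr^3/8}\big)
 \le\exp\Big(C\sum_j\sum_{r\ge\max\{2,d_j/C\}}e^{-cnr^3}\Big)\le e^{I/m}.
\]
By Jensen's inequality and Lemma~\ref{lem:paths},
$\av{\Gamma_q^{3/2}}\le\E_{Z,Z'}e^{CI/m}\le1+C/m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
By Corollary~\ref{cor:sparse}, the following holds with a probability that tends to one as
$q_0\to\infty$: the cube $\mathsf Q_0$ is not sparse, and at least half of the $q_0$ end cells are not
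sparse. On this event, let $\zeta$ be the uniform density on the union of the small cubes of the
packets of those end cells. It is at most $Cm^3/q_0$ times the indicator of the union of all end cells.
Since $\av{u(x)^2}=\rho$, \eqref{eq:far} shows that the mean of $\av{\zeta,K\zeta}$ on this event is
$O(1/q_0)$ for fixed $m,n,\lambda$.

Let $\mathcal G$ be the part of the event on which $\av{\zeta,K\zeta}\le m^{-2}$. Its probability tends
to one as $q_0\to\infty$, uniformly in $L,\mu,s$. The kernel $K$ is positive semidefinite and
$K(0,0)\le1$. So on $\mathcal G$
\[
 \int R(0,y)\zeta(y)\,dy=1-\int K(0,y)\zeta(y)\,dy\ge1-\frac1m .
\]
By Lemma~\ref{lem:cross} and $R(y,y)\le1$, we have $R(0,y)\le\sqrt{\Gamma_qR(0,0)}$ on the part of the
support of $\zeta$ that belongs to $q$. Since $\Gamma_q\ge1$, Jensen's inequality gives
\[
 R(0,0)^{-3/2}\le\Big(1-\frac1m\Big)^{-3}\Big(1+\frac2{q_0}\sum_q(\Gamma_q^{3/2}-1)\Big)
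 \qquad\text{on }\mathcal G .
\]
By Lemma~\ref{lem:gamma} the right side has mean at most $1+C/m$. On the complement we use
\eqref{eq:crude} and H\"older's inequality:
\[
 \av{R(0,0)^{-3/2}\one_{\mathcal G^c}}\le\lambda^{-3/2}\rho^{3/4}\av{\one_{\mathcal G^c}}^{1/4}.
\]
This is at most $1/m$ if $q_0$ is large, which determines $L_0$. Thus
$\av{R(0,0)^{-3/2}}\le1+C/m$. H\"older's inequality and Lemma~\ref{lem:mf} give
\[
 \Big\langle\frac g{\alpha_0R(0,0)}\Big\rangle\le(1+o(1))\Big(1+\frac Cm\Big).
\]
Choose first $m$ and then $n$ large. Neither choice depends on $\lambda$. The bound on $\rho$ is part
of Lemma~\ref{lem:mf}.
\end{proof}

\section{Estimating the structure factor}\label{sec:S}

In this section $s=0$ and $\lambda\le k^2\le\mu/\ell$. We write $\eta'$ for errors that can be made
arbitrarily small by choosing the parameters as in Theorem~\ref{thm:main}. Put
$S_j=\int\omega^jS(k,d\omega)$. By \eqref{eq:GD} and \eqref{eq:fsum} with $h=\cos(k\cdot x)$,
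\begin{equation}\label{eq:moments}
 S_{-1}\le\frac{1+\eta'}{2\rho\,\widehat v(k)}\le\frac{1+\eta'}{c_s^2},\qquad
 S_1\le T(k)+\frac\lambda{\sqrt\rho}\le(1+\eta')k^2 .
\end{equation}
For a lower bound on $S(k)$ we use the longitudinal momentum density. Let
$\xi(x)=\frac k{|k|}\sin(k\cdot x)$, and put
\[
 \mathfrak d=\xi\cdot\nabla+\tfrac12\dv\xi,\qquad\cD=\sum_z\mathfrak d_z,\qquad
 \mathcal M_j=\frac2{\av N}\av{\cD\Psi,(H-E)^j\cD\Psi}.
\]

\begin{lemma}\label{lem:momentum}
We have $\mathcal M_{-1}\le\frac14$, $\ \mathcal M_1\le\frac14(1+\eta')c_s^2k^2$ and
$S(k)\mathcal M_0\ge\frac14k^2$.
\end{lemma}

\begin{proof}
Integration by parts gives $\av{G\Psi,\cD\Psi}=-\frac12\av{\sum_z\xi(z)\cdot\nabla_zG}$. The square of
this is at most $\frac18\av N\cE(G)$, which proves the first claim. For
$G=\sum_z\cos(k\cdot z)$ it equals $|k|\av N/4$, which proves the third.

The quantity $\av{\cD\Psi,(H-E)\cD\Psi}$ is at most half the second derivative, at $t=0$, of the energy
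of $e^{-t\cD}\Psi$. This follows from lower semicontinuity of the form of $H-E$. We estimate half the
second derivative of each term in $H$.

\emph{Kinetic energy and field.} The one-particle density matrix is diagonal in momentum. A particle
of momentum $p$ contributes
\[
 \frac14\sum_\pm\Big(\frac{k\cdot p}{|k|}\pm\frac{|k|}2\Big)^2\big(T(p\pm k)-T(p)\big)
 \le C_0k^2(p^2+k^2),
\]
because $|\nabla^2T|\le C_0$ and $\nabla T(0)=0$. The field contributes at most
$\lambda\sqrt\rho\,\|\mathfrak d1\|_2^2\le\sqrt\rho\,k^2L^3$. By Lemma~\ref{lem:mf} the total is at
most $(C_0k^2+o(1))k^2\av N$.

\emph{Interaction.} Let $\Theta_t$ be the flow of $\xi$, and let $\jmath_t$ be its Jacobian. We need
the second derivative of the mean of $U(\Theta_tX)$. Up to the multiple of $N$ in \eqref{eq:U}, a
change of variables gives
\[
 U(\Theta_tX)=\eps n\int F\big(\nu_t(x)/n\big)\jmath_t(x)\,dx,\qquad
 \nu_t(x)=\sum_zw(\Theta_tz-\Theta_tx).
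\]
The second derivative at $t=0$ is
\begin{equation}\label{eq:virial}
 \eps n\int\Big[F''\frac{\dot\nu^2}{n^2}+F'\frac{\ddot\nu+2\dot\nu\dot\jmath}n+F\,\ddot\jmath\Big]dx .
\end{equation}
Here $\dot\jmath=O(|k|)$ and $\ddot\jmath=O(k^2)$. The vector fields $\xi$ and $\xi\cdot\nabla\xi$
have Lipschitz constants $O(|k|)$ and $O(k^2)$, and only their differences between $z$ and $x$ enter
$\dot\nu$ and $\ddot\nu$. These differences also compensate the singularities of the derivatives of
$w$ at the origin. So $\dot\nu(x)/|k|$ and $\ddot\nu(x)/k^2$ have the form $X(h)$ with
$|h|+|\nabla h|\le Ce^{-|\,\cdot\,-x|/2}$.

By \eqref{eq:lln}, we may therefore replace $X$ by the measure $\rho_\mu\,dz$ in the mean of
\eqref{eq:virial}. The error is $o(1)\,nk^2L^3$, uniformly in $k$. Near this measure $F$ is quadratic,
and the transported density has derivative $-\rho_\mu\dv\xi$. So for this measure \eqref{eq:virial}
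equals $\rho_\mu^2\widehat v(k)k^2L^3/2$.

Adding the terms and multiplying by $2/\av N$, we find
$\mathcal M_1\le k^2(\mu/2+C_0k^2+o(1))$. Since $k^2\le\mu/\ell$ and $c_s^2=2\mu$, this is the second
claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
By \eqref{eq:moments}, $S(k)\le\sqrt{S_1S_{-1}}\le(1+\eta')|k|/c_s$. By Lemma~\ref{lem:momentum},
\[
 S(k)\ge\frac{k^2}{4\mathcal M_0}\ge\frac{k^2}{4\sqrt{\mathcal M_1\mathcal M_{-1}}}
 \ge(1-\eta')\frac{|k|}{c_s}.
\]
The integral in \eqref{eq:S} equals $S_1/(c_s|k|)+c_s|k|S_{-1}-2S(k)$. By the same bounds it is at
most $\eta'S(k)$.
\end{proof}

\appendix
\section{Random paths that rarely meet}

Paths of the following kind were introduced in \cite{BPP}. Building them from independent
contributions on dyadic scales follows \cite{HM}, and versions with prescribed endpoints appear in
\cite{AMMSS,GaS}.

\begin{lemma}\label{lem:paths}
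For each $q$ there is a random $9$-Lipschitz map $Z:\{0,\dots,2^q\}\to\R^2$ that vanishes at both ends
and has the following property. Let $Z'$ be an independent copy, let $c>0$, and put
$I=\sum_je^{-c|Z(j)-Z'(j)|}$. Then there is a $C$, depending only on $c$, such that
$\E e^{\theta I}\le(1-C\theta)^{-1}$ for $0\le\theta<1/C$.
\end{lemma}

\begin{proof}
For $0\le l<q$, attach to each multiple of $2^l$ in $(0,2^q)$ an independent uniform point of
$[0,1]^2$. Let $Z_l$ be the piecewise linear interpolation of these values, with value zero at both
ends. Put $Z=\sum_l2^{3l/4}Z_l$. Its Lipschitz constant is at most $\sqrt2\sum_l2^{-l/4}\le9$.

Let $\mathcal F_j$ be generated by $Z'$ and by the variables on which $Z(0),\dots,Z(j)$ depend. Let
$j'>j$, and suppose that $r=\min\{j'-j,2^q-j'\}\ge2$. Choose $l$ with $r/4<2^l\le r/2$. The variable
attached to a multiple of $2^l$ nearest to $j'$ is independent of $\mathcal F_j$. It enters $Z(j')$
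with a coefficient of at least $2^{3l/4}/2$. So the conditional density of $Z(j')$ is at most
$Cr^{-3/2}$, which is summable in $j'$. Hence
\[
 \E\Big[\sum_{j'\ge j}e^{-c|Z(j')-Z'(j')|}\,\Big|\,\mathcal F_j\Big]\le C .
\]
Expand $I^p$, order the indices, and condition successively. This gives $\E I^p\le p!\,C^p$, and the
claim follows by summing the exponential series.
\end{proof}

\end{document}
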